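# Stable Heating and Loss of Conservation Laws in Driven Quantum Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** A generic quantum many-body system under periodic or quasi-periodic driving is expected to conserve nothing and to heat to infinite temperature. We prove that, in every dimension $d\ge2$, this happens on a non-empty open set of local drives. The set can be centred at a nearest-neighbour spin-½ drive that is analytic in time. On this set, in infinite volume, at fixed coupling and for all times, local operators spread ballistically, infinite-temperature correlations decay exponentially, no quasi-local conserved quantity exists, and almost every product state converges exponentially fast to the infinite-temperature state. The result also covers most Floquet circuits of a fixed architecture with large local dimension. The proof combines quantum expanders with Toom's stability argument, run along a spatial direction.

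## 1 Introduction

Most theorems on driven quantum many-body systems say that they heat slowly. If the driving is fast, or weak and non resonant, a few extensive observables are almost conserved for exponentially or stretched exponentially long times [1, 9, 10, 13]. This regime is called prethermal because it is expected to end: a generic driven interacting system should approach the infinite-temperature state [8, 17, 25]. As far as we know, this has not been proved for any open set of local drives on $\mathbb Z^d$.

Here we construct such a set. We consider spin systems on $\mathbb Z^d$, $d\ge2$, with Hamiltonian

$$H(t)=H_*(t)+W(t). \tag{1.1}$$

The term $H_*$ is a suitable time periodic nearest-neighbour Hamiltonian, and $W$ is any sufficiently small local perturbation. We require of $W$ no symmetry, randomness or regularity in time. In particular, it may be quasi-periodic with arbitrary frequencies. If $A$ is a traceless local observable and $A(t)=U^*(t)AU(t)$, then for all large $t$:

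- (i) the part of $A(t)$ supported in any given box of side $ct$ has normalized Hilbert–Schmidt norm $\lesssim e^{-ct}$;
- (ii) the infinite-temperature correlation of $A(t)$ with any extensive quasi-local operator is exponentially small, so that no such operator is conserved;
- (iii) for almost every product state $\psi$, the expectation $\langle\psi,A(t)\psi\rangle$ is exponentially small.

A simple example lives on the square lattice. Tile it by $2\times2$ plaquettes in two ways, one shifted diagonally from the other. Apply a fixed unitary to every plaquette of the first tiling, then a fixed unitary to every plaquette of the second, and repeat. For local dimension $q$, the pairs of unitaries for which we prove (i)–(iii), together with their stability, have Haar measure at least $1-O(1/q)$.

**Heating in classical and quantum systems.** In classical mechanics, stable mixing comes from uniform hyperbolicity. This is a finite-time condition, it survives perturbations, and it implies exponential decay of correlations even for infinite lattices of weakly coupled maps [5].

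For quantum spins, decay of correlations at all times is known in Clifford automata [14] and in dual-unitary circuits and their higher-dimensional versions [4, 19]. These models satisfy exact algebraic identities, which a generic perturbation destroys. Kos, Bertini and Prosen [16] studied perturbed dual-unitary circuits by path sums and obtained rigorous results in restricted settings. Floquet circuits with Haar distributed gates have been solved in the limit $q\to\infty$ [7].

Circuits whose gates are resampled at every time step can be analyzed at finite $q$ [21, 22], because averaging removes interference. Kinetic results such as [18] concern a limit of vanishing coupling. The thermalization theorem of [23] concerns infinite-time averages in finite volume, under a spectral non-degeneracy assumption.

**Main novelties and related literature.** Gallone and Langella [13] consider $J\cdot N+\varepsilon V(\omega t)$ with $(J,\omega)$ Diophantine. They prove that each number operator $N^{(\alpha)}$ is quasi-conserved for a stretched exponential time; see [12] for a recent improvement in the autonomous case. Those results bound the lifetime of conservation laws from below. We work with the same norms and prove that on an open set of drives every conservation law is lost at a positive rate. The dynamics is deterministic, and neither $q\to\infty$ nor a weak coupling limit is taken.

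The proof uses several known ideas:

- Correlations are written as sums over histories of the support of an operator. For random circuits this picture, including the special role of $d\ge2$, is developed in [21, 22].
- The finite-time condition that replaces hyperbolicity is a quantum expander property [15]. We verify it by an argument of Pisier [24].
- Lemma 4.1 is a version of Toom's stability argument [28], in the spirit of [11, 27].
- The norm bound on sums of fault paths is borrowed from quantum fault tolerance [2, 3].

The main new observation is that expander gates force the support to obey a rule of Toom's type, in which a *spatial* coordinate plays the role of time. We also need a Peierls estimate for interfering amplitudes (Lemma 4.3), since the union bound is unavailable.

**Structure of the work.** Section 2 contains the setting, the theorems and two applications. Section 3 states the expansion on which they rest. Section 4 collects the combinatorial tools, Section 5 proves the expansion, and Section 6 derives the theorems. Random gates are treated in Appendix A.

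**Notation.** On lattices, $|v|$ is the $\ell^\infty$ norm. A *walk* is a sequence of lattice points with steps of size at most $1$, and its length is the number of steps. A *box of side $R$* is a translate of $\{1,\dots,R\}^d$. We write $\mathrm{Ad}_g(A)=gAg^*$.

## 2 Setting and Main Results

Each site of $\mathbb Z^d$ carries a copy of $\mathbb C^q$. An interaction $Q=\sum_SQ_S$ is a family of operators $Q_S$ supported in finite connected sets $S$. As in [1, 13], for interactions $Q$ and $V(\varphi)$, $\varphi\in\mathbb T^m$, we set

$$\|Q\|_\kappa=\sup_x\sum_{S\ni x}e^{\kappa|S|}\|Q_S\|_{\rm op},\qquad \|V\|_{\kappa,\rho}=\sup_x\sum_{S\ni x}\sum_{l\in\mathbb Z^m}e^{\kappa|S|+\rho|l|}\|(\widehat V_S)_l\|_{\rm op}.$$

The spaces $\mathcal O_\kappa$ and $\mathcal O_{\kappa,\rho}$ consist of the interactions with finite norm.

A *drive* is a measurable family $H(t)$ of interactions with self-adjoint terms and $\sup_t\|H(t)\|_\kappa<\infty$ for some $\kappa>0$. It generates automorphisms $\mathcal U_{t,s}(A)=U(t,s)AU(t,s)^*$, which are norm limits of the dynamics obtained by keeping finitely many terms. The Heisenberg evolution is $A(t)=\mathcal U_{0,t}(A)$. We shall use the Lieb–Robinson bound: for some $C,\mu,v>0$, and for $A,A'$ supported in $X,X'$,

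$$\|[\mathcal U_{t,s}(A),A']\|_{\rm op}\le C|X|\,\|A\|_{\rm op}\|A'\|_{\rm op}\,e^{-\mu(\mathrm{dist}(X,X')-v|t-s|)}. \tag{2.1}$$

Both facts are standard, see [20].

Let $\mathrm{tr}$ be the normalized trace, that is, the infinite-temperature state. Let $\mathcal K$ be the completion of the local operators in the norm $\|A\|_2=\mathrm{tr}(A^*A)^{1/2}$. The maps $\mathcal U_{t,s}$ are unitary on $\mathcal K$. The normalized partial trace over $S$ is an orthogonal projection $\mathcal T_S$ on $\mathcal K$. For finite $S$, the operator

$$\mathsf P_S=\prod_{x\in S}(1-\mathcal T_x)\prod_{x\notin S}\mathcal T_x$$

projects onto the operators whose support is exactly $S$, and $\sum_S\mathsf P_S=1$.

We say that a drive is **scrambling with rate $c>0$** if the following holds for all real $s,t$. Whenever $X$ and $B$ are boxes of side at most $c|t-s|$, and $A$ is traceless and supported in $X$,

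$$\sum_{S:\ |S\setminus B|\le c|t-s|}\|\mathsf P_S\,\mathcal U_{t,s}(A)\|_2^2\;\le\;e^{-2c|t-s|}\|A\|_2^2. \tag{2.2}$$

Thus, up to an exponentially small part, the evolved operator acts on linearly many sites outside any prescribed box of linear size.

**Hamiltonian of the model.** For $n\in\mathbb Z$, the cubes $z+\{0,1\}^d$ with $z\in(n,\dots,n)+2\mathbb Z^d$ tile the lattice. A *cube drive* is a drive $H_0(t)$ which, for $t\in[n,n+1)$, is a sum of terms each supported in one cube of the $n$-th tiling. Its evolution over $[n,n+1]$ is a product of unitaries on these cubes, which we call its *gates*.

On the operators of a cube $C$, define

$$\Pi=\sum_{\varnothing\ne S\subsetneq C}\mathsf P_S .$$

A gate $g$ is a **$\delta$-expander** if

$$\lambda(g):=\|\Pi\,\mathrm{Ad}_g\,\Pi\|\le\delta, \tag{2.3}$$

where the norm is that of operators on $\mathcal K$. In words, a traceless operator that misses some site of the cube is mapped, up to a relative error $\delta$, to one that acts on every site. Note that $\lambda(g^*)=\lambda(g)$. Perturbations are measured by

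$$\|W\|^{\rm av}_\kappa=\sup_{n\in\mathbb Z}\,\sup_x\sum_{S\ni x}e^{\kappa|S|}\int_n^{n+1}\|W_S(t)\|_{\rm op}\,dt\;\le\;\sup_t\|W(t)\|_\kappa .$$

### 2.1 Stability of Scrambling

**Theorem 2.1 (Perturbations of expander drives).** *Let $d\ge2$. There are $\delta_0,\kappa_0,c>0$, depending only on $d$, with the following property. If $H_0$ is a cube drive whose gates are all $\delta_0$-expanders, and $W$ is a drive with $\|W\|^{\rm av}_{\kappa_0}\le\delta_0$, then $H_0+W$ is scrambling with rate $c$.*

**Theorem 2.2 (Open sets of scrambling drives).** *Let $d\ge2$, $q\ge2$ and $\kappa>0$. There are $\varepsilon_*,c>0$ and a nearest-neighbour Hamiltonian $H_*(\vartheta)$, periodic in space and a trigonometric polynomial in $\vartheta\in\mathbb T$, such that for every $\gamma\ne0$ the drive*

$$\gamma H_*(\gamma t)+W(t),\qquad \sup_t\|W(t)\|_\kappa\le\varepsilon_*|\gamma|,$$

*is scrambling with rate $c|\gamma|$. In particular, for every $\omega\in\mathbb R^m\setminus\{0\}$ and $\rho>0$, the set of self-adjoint $V\in\mathcal O_{\kappa,\rho}$ for which $V(\omega t)$ is scrambling has non-empty interior.*

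Some comments are in order.

- The gates in Theorem 2.1 may be all equal, or may vary arbitrarily in space and time.
- The perturbation need not respect the circuit structure. The perturbed dynamics has in general no strict light cone.
- If a spatial period is regarded as a single site, then $H_*$ is translation invariant.

### 2.2 Heating and Conservation Laws

Given a state $\varrho$ and one-site unitaries $u=(u_x)_{x\in\mathbb Z^d}$, let $\varrho_u$ be the state obtained by rotating each site $x$ by $u_x$.

**Theorem 2.3 (Heating).** *Let $H$ be scrambling with rate $c$, and let $A$ be a traceless local operator.*

*(i) If $A$ and $A'$ are each supported in a box of side at most $c|t-s|$, then*
$$|\mathrm{tr}(A'\,\mathcal U_{t,s}(A))|\le e^{-c|t-s|}\|A\|_2\|A'\|_2 .$$

*(ii) For every $\kappa>0$ there are $c'>0$, independent of $A$, and $C_A$ such that*
$$\sum_S|\mathrm{tr}(Q_S\,\mathcal U_{t,s}(A))|\le C_A\|Q\|_\kappa\,e^{-c'|t-s|}\qquad\forall Q\in\mathcal O_\kappa. \tag{2.4}$$
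*Consequently, let $Q(t)$ be a bounded family in $\mathcal O_\kappa$ that is conserved, in the sense that $\sum_S\mathrm{tr}(Q_S(t)\,\mathcal U_{t,s}(A))$ is independent of $t$ for all $s$ and all traceless local $A$. Then $Q(t)$ commutes with every local operator.*

*(iii) Let $\varrho$ be any state, and let the $u_x$ be independent and Haar distributed. Almost surely, for every local operator $O$ there is a constant $C_{O,u}$ such that*
$$|\varrho_u(O(t))-\mathrm{tr}\,O|\le C_{O,u}\,e^{-ct/10}\qquad\forall t\ge0 .$$

We add three remarks.

- For a pure product state $\varrho$, item (iii) says that almost every product state heats. Equivalently, if the drive is conjugated by random one-site unitaries, then any state fixed in advance heats almost surely. This includes ground states and Gibbs states of any Hamiltonian.
- Estimate (2.4) says that the linear response of $A$ to an initial state proportional to $e^{\beta Q}$ decays exponentially, for every $Q$.
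- The theorems do not cover $d=1$. They do not show that a prescribed translation invariant state heats under a prescribed translation invariant drive. Nor do they reach the regime of [13] in which the Diophantine constants are fixed and $\varepsilon\to0$.

### 2.3 Applications: Random Floquet Circuits and Number Operators

#### 2.3.1 Random Floquet circuits

**Proposition 2.4.** *If $g$ is Haar distributed on the unitary group of a cube, then $\mathbb E\,\lambda(g)\le C_d/q$.*

Choose two Haar gates once, and use them on all cubes at even and at odd times respectively. By Markov's inequality and Theorem 2.1, with probability at least $1-2C_d/(\delta_0q)$ this Floquet circuit is scrambling, and so are all its small perturbations. Moreover, $\lambda(g)$ does not change when $g$ is multiplied on either side by one-site unitaries. One-site kicks between the layers are therefore allowed, of any strength and with any dependence on space and time.

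#### 2.3.2 Number operators

Let $N^{(\alpha)}=\sum_xN^{(\alpha)}_x$, $\alpha=1,\dots,r$. Assume that the one-site terms are self-adjoint, commute, are uniformly bounded and have integer spectrum.

**Corollary 2.5.** *Let $d,m,q\ge2$ and $\kappa,\rho,\varepsilon>0$. There is an open dense set of $(J,\omega)\in\mathbb R^{r+m}$ for each of which*

$$J\cdot N+\varepsilon V(\omega t)$$

*is scrambling for a non-empty open set of self-adjoint $V$ with $\|V\|_{\kappa,\rho}<1$.*

Hence, for a residual set of $(J,\omega)$, arbitrarily small analytic perturbations destroy all conservation laws, and do so stably. This is consistent with [13], where the smallness threshold depends on the Diophantine constants.

## 3 Expansion Results

Fix $s<t$, boxes $X$ and $B$ of side at most $R$, and a traceless operator $A$ supported in $X$. The integers cut $[s,t]$ into intervals $I_0,\dots,I_T$, with $T\ge t-s-1$. Only the first and the last can be shorter than $1$.

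After a translation, the cubes driven during $I_n$ are

$$C_v=z+\{0,1\}^d,\qquad v=(z,n)\in\mathbb Z^{d+1},\quad z\in(n,\dots,n)+2\mathbb Z^d,$$

and the cube labelled by the origin meets $X$. We call $v$ a *vertex* of *layer* $n$, and we write $\mathcal T_v=\mathcal T_{C_v}$. Let $Z_0$ be the set of vertices of layer $0$ whose cubes meet $X$. Let $Z_T$ be the set of vertices of layer $T$ whose cubes meet $B$. Both sets have diameter at most $R$.

For $0<\theta<1$, define the damping operator

$$\mathcal D=\prod_{v\in\text{layer }T,\ v\notin Z_T}\big(\mathcal T_v+\theta(1-\mathcal T_v)\big).$$

On the range of $\mathsf P_S$ it acts as a scalar not smaller than $\theta^{|S\setminus B|}$.

**Proposition 3.1 (Fault expansion).** *Let $d\ge2$, and let the gates of $H_0$ be $\theta$-expanders. Let $W$ have finitely many terms and satisfy $\|W\|^{\rm av}_{\log(1/\theta)}\le2^{-d-1}$. Suppose that $T\ge8(R+1)$. Then, for the dynamics of $H_0+W$,*

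$$\mathcal D\,\mathcal U_{t,s}(A)=\sum_F\Psi_F ,$$

*a finite sum over finite sets $F$ of vertices, with the following properties.*

*(a) For every finite set $E$, $\ \big\|\sum_{F\supset E}\Psi_F\big\|_2\le(7\theta)^{|E|}\|A\|_2$.*

*(b) If $\Psi_F\ne0$, then for some $n\ge T/8$ there is a walk that starts at the origin, has length at most $8n$, and visits $n$ distinct points of $F$.*

### 3.1 Ideas of the Proofs

Follow the support of the operator through the circuit, and call a vertex *active* if the support enters or leaves its cube. By (2.3), an active vertex has either all its inputs or all its outputs in the support, up to a small amplitude. The exceptions are the *faults*. So are the vertices touched by the perturbation, and those where the damping acts.

Away from faults, an active vertex therefore has active neighbours in every diagonal spatial direction, all in its past or all in its future. We forget which of the two occurs, and use the first spatial coordinate as a clock. Each active vertex then has two active successors, one on each side in the second spatial coordinate. Toom's argument shows that such a branching structure can be stopped only by a dense chain of faults.

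For example, a support that grows for a time $T/2$ and then shrinks back must have faults along its whole equator. In $d\ge2$ the equator has at least of order $T$ points. In $d=1$ it has two, and the argument fails.

Finally, different histories interfere, and the sum of their norms is far too large. We specify only the faults along the chain. Everything else is resummed by unitarity.

## 4 Fault Sets and Their Properties

### 4.1 A Lemma of Toom Type

For $v=(z,n)\in\mathbb Z^{d+1}$, write $h(v)=z_1$ and $y(v)=z_2$.

**Lemma 4.1.** *Let $\Sigma\subset\mathbb Z^{d+1}$ be finite. Suppose that some of its points, called terminal, are partitioned into classes, and that every other $v\in\Sigma$ has two children $v^\pm\in\Sigma$ with*

$$|v^\pm-v|=1,\qquad h(v^\pm)=h(v)+1,\qquad y(v^\pm)=y(v)\pm1 .$$

*Let $\mathsf r(\Sigma)$ be the sum of the diameters of the classes. Suppose that $a,b\in\Sigma$ are joined by a chain in $\Sigma$ with steps of size at most $2$. Then, for some $n\ge1$, there is a walk from $a$ to $b$ that meets at least $n$ classes and has length at most*

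$$4(n-1)+2\,\mathsf r(\Sigma)-\big(y(a)-y(b)\big). \tag{4.1}$$

*Proof.* Consider a subset $K\subset\Sigma$ that contains the children of its non-terminal points and the whole class of each of its terminal points. Consider also a set of *links*, which are pairs of points of $K$ at distance at most $2$. Form the graph on $K$ whose edges are the links, the parent–child pairs, and the pairs in a common class.

We claim that, if this graph is connected, the conclusion holds for all $a,b\in K$, with $\mathsf r(K)$ in place of $\mathsf r(\Sigma)$ and counting only classes contained in $K$. The lemma follows by linking all pairs of $\Sigma$ at distance at most $2$ and taking the component of $a$. We prove the claim by induction on $2|K|+\#\text{links}$.

*Case 1: there is a link $\{u,w\}$.* Remove it. If $a$ and $b$ still lie in the same component, apply the inductive hypothesis to that component. Otherwise there are exactly two components, say $K_1\ni a,u$ and $K_2\ni w,b$. Join the inductive walks from $a$ to $u$ and from $w$ to $b$ by at most two steps. The resulting walk meets at least $n=n_1+n_2$ classes, and its length is at most

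$$4(n-2)+2\,\mathsf r(K)-\big(y(a)-y(b)\big)+\big(y(u)-y(w)\big)+2 .$$

Since $y(u)-y(w)\le2$, this gives (4.1).

*Case 2: there are no links, and some point is not terminal.* Choose a non-terminal $v\in K$ with minimal $h$. It has no parent in $K$, so its only edges lead to $v^\pm$. Delete $v$ and add the link $\{v^+,v^-\}$. The graph stays connected, and the induction parameter decreases. If $a=v$, replace $a$ by $v^+$. If $b=v$, replace $b$ by $v^-$. Each replacement costs one step of the walk and increases $y(a)-y(b)$ by one, so (4.1) is preserved.

*Case 3: there are no links, and all points are terminal.* Then $K$ is a single class. A shortest walk has length at most $\mathsf r(K)$, and $y(a)-y(b)\le\mathsf r(K)$. Hence (4.1) holds with $n=1$. ∎

### 4.2 A Peierls Estimate for Amplitudes

Put $D=d+1$ and $\eta=2^{-D-7}$. A dyadic cube of side $2^j$ is a set $2^jk+\{0,\dots,2^j-1\}^D$ with $k\in\mathbb Z^D$. We call a finite set $E\subset\mathbb Z^D$ *thick* if, for every $v\in E$ and every $j\ge0$ with $2^j\le|v|$, the dyadic cube of side $2^j$ containing $v$ has at least $\eta2^{j/2}$ points of $E$. A finite union of thick sets is thick.

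**Lemma 4.2.** *(i) There are at most $C_1^n$ thick sets with $n\ge1$ points, where $C_1=C_1(d)\ge1$.*

*(ii) If a walk from the origin of length at most $8n$ visits $n$ distinct points of $F$, then $F$ contains a thick set with at least $n/2$ points.*

*Proof.* (i) Let $E$ be thick, with $n$ points. Using the largest admissible $j$ in the definition, we get $|v|<2(n/\eta)^2$ for all $v\in E$. Hence $E\subset[-2^J,2^J)^D$ for some $J\le Cn$ that depends only on $n$ and $d$.

A dyadic cube of side $2^j$ that meets $E$ is either one of the $2^D$ cubes in $[-2^j,2^j)^D$, or contains at least $\eta2^{j/2}$ points of $E$. The total number of occupied dyadic cubes with $0\le j\le J$ is therefore at most

$$\sum_{j=0}^J\big(2^D+n\,2^{-j/2}/\eta\big)\le Cn .$$

The set $E$ is determined by listing, from the largest scale down, which of the $2^D$ halves of each occupied cube are occupied. This takes at most $C'n$ bits.

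(ii) Start from the $n$ given points. As long as some dyadic cube of side $2^j\le8n$ contains a positive number of the remaining points, but fewer than $\eta2^{j/2}$, delete these points. Each cube is used at most once.

For $2^j\le8n$, the walk splits into at most $16n2^{-j}$ pieces of length at most $2^j$. Each piece meets at most $2^D$ dyadic cubes of side $2^j$. So the number of deleted points is at most

$$16\cdot2^D\eta\,n\sum_{j\ge0}2^{-j/2}\le n/2 .$$

All the points satisfy $|v|\le8n$, so the remaining set is thick. ∎

**Lemma 4.3.** *Let $\Psi_F$ be vectors of a normed space, indexed by the finite sets $F\subset\mathbb Z^D$, of which only finitely many are non-zero. Let $n_0>0$ and $\epsilon\le1/(4eC_1)$. Assume that:*

- *$\|\sum_{F\supset E}\Psi_F\|\le\epsilon^{|E|}$ for every finite $E$;*
- *every $F$ with $\Psi_F\ne0$ contains a thick set with at least $n_0$ points.*

*Then $\|\sum_F\Psi_F\|\le e^{-n_0}$.*

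*Proof.* Let $\chi(F)=1$ if $F$ contains a thick set with at least $n_0$ points, and $\chi(F)=0$ otherwise. By Möbius inversion,

$$\chi(F)=\sum_{E\subset F}\mathsf m(E),\qquad \mathsf m(E)=\sum_{E'\subset E}(-1)^{|E\setminus E'|}\chi(E'),\qquad|\mathsf m(E)|\le2^{|E|}.$$

Clearly $\mathsf m(E)=0$ if $|E|<n_0$.

Suppose that $E$ is not thick. Since unions of thick sets are thick, some $v\in E$ belongs to no thick subset of $E$. Then $\chi(E')=\chi(E'\setminus\{v\})$ for all $E'\subset E$, and so $\mathsf m(E)=0$. Therefore

$$\sum_F\Psi_F=\sum_F\chi(F)\Psi_F=\sum_{E\text{ thick},\ |E|\ge n_0}\mathsf m(E)\sum_{F\supset E}\Psi_F .$$

By Lemma 4.2(i), the norm of this sum is at most $\sum_{n\ge n_0}(2C_1\epsilon)^n\le e^{-n_0}\sum_{n\ge1}2^{-n}=e^{-n_0}$. ∎

## 5 Proof of Expansion Results

### 5.1 Construction of the Expansion

In the interaction picture, the evolution over $I_n$ is

$$\Big(\bigotimes_{v\in\text{layer }n}\mathrm{Ad}_{g_v}\Big)\,\mathcal W_n .$$

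Here $g_v$ is the gate of $C_v$ if $0<n<T$, and is some unitary on $C_v$ if $n\in\{0,T\}$. The automorphism $\mathcal W_n$ is generated by the terms $W_S$, conjugated by the partial evolution of $H_0$.

This conjugation preserves the norm of $W_S$. It enlarges its support to the cubes of the set $Y$ of vertices of layer $n$ whose cubes meet $S$. We have $|Y|\le|S|$, and $Y$ is connected by steps of size $2$. Call $\widetilde W_Y$ the sum of the conjugated terms with a given $Y$, and put $w_Y=2\int_{I_n}\|\widetilde W_Y\|_{\rm op}$. A cube has $2^d$ sites, so the hypothesis on $W$ gives

$$\sum_{Y\ni v}w_Y\,\theta^{-|Y|}\le1\qquad\text{for every vertex }v. \tag{5.1}$$

**Perturbation faults.** The Dyson series of $\mathcal W_n$ is a sum over sequences $(Y_1,\dots,Y_p)$ of time-ordered integrals of products of the maps $-\mathrm i[\widetilde W_{Y_i},\cdot\,]$. It converges absolutely, since $W$ has finitely many terms. Let $\mathcal W_n^{P}$ be the sum of the terms with $\bigcup_iY_i=P$. It acts only on the cubes of $P$, and $\mathcal W_n=\sum_P\mathcal W_n^P$.

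**Gate faults.** Let $\mathcal G_v$ be $\mathrm{Ad}_{g_v}$, multiplied by the factor of $\mathcal D$ at $v$ when there is one. We split $\mathcal G_v=\mathcal G_v^0+\mathcal G_v^1$ as follows.

| vertex $v$ | $\mathcal G^0_v$ | $\mathcal G^1_v$ |
|---|---|---|
| in layer $0$, or in $Z_T$ | $\mathrm{Ad}_{g_v}$ | $0$ |
| in layer $n$ with $0<n<T$ | $\mathrm{Ad}_{g_v}-\Pi\,\mathrm{Ad}_{g_v}\Pi$ | $\Pi\,\mathrm{Ad}_{g_v}\Pi$ |
| in layer $T$, outside $Z_T$ | $\mathcal T_v$ | $\theta(1-\mathcal T_v)\mathrm{Ad}_{g_v}$ |

In every case

$$\|\mathcal G_v\|\le1,\qquad\|\mathcal G_v^0\|\le2,\qquad\|\mathcal G_v^1\|\le\theta. \tag{5.2}$$

Both parts commute with $\mathcal T_v$, and they satisfy $\mathcal G_v^0\mathbb 1=\mathbb 1$ and $\mathcal G^1_v\mathbb 1=0$.

For finite sets $G$ and $P$ of vertices, with parts $G_n$ and $P_n$ in layer $n$, define

$$\mathcal L_n=\Big(\bigotimes_{v\in G_n}\mathcal G_v^1\otimes\bigotimes_{v\in\text{layer }n,\ v\notin G_n}\mathcal G_v^0\Big)\mathcal W_n^{P_n},\qquad \Psi_{G,P}=\mathcal L_T\cdots\mathcal L_0A .$$

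Finally, set $\Psi_F=\sum_{G\cup P=F}\Psi_{G,P}$. Only finitely many terms are non-zero, because $A$ is local, $W$ has finitely many terms and $\mathcal G^1_v\mathbb 1=0$. Their sum is $\mathcal D\,\mathcal U_{t,s}(A)$.

### 5.2 Proof of Proposition 3.1(a)

We first show that, for every finite subset $E_n$ of layer $n$,

$$\Big\|\sum_{P\supset E_n}\mathcal W_n^P\Big\|\le(e\theta)^{|E_n|}. \tag{5.3}$$

In the Dyson series, resum all the terms whose set $Y$ is disjoint from $E_n$. They produce unitary propagators on $\mathcal K$. What remains is a sum over sequences of sets $Y_i$ that meet $E_n$ and together cover it. For such a sequence $\sum_i|Y_i|\ge|E_n|$. Hence the norm is at most

$$\theta^{|E_n|}\sum_{p\ge0}\frac1{p!}\Big(\sum_{Y\cap E_n\ne\varnothing}w_Y\theta^{-|Y|}\Big)^p ,$$

and (5.1) gives (5.3).

Now group the pairs $(G,P)$ with $G\cup P\supset E$ according to $E'=G\cap E$. For fixed $E'$, the only constraint on $P$ is $P\supset E\setminus E'$, and the sum factorizes over the layers. The sum over $G$ puts $\mathcal G^1_v$ on $E'$, puts $\mathcal G_v^0$ on $E\setminus E'$, and puts the contraction $\mathcal G_v$ everywhere else. By (5.2) and (5.3),

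$$\Big\|\sum_{F\supset E}\Psi_F\Big\|_2\le\sum_{E'\subset E}\theta^{|E'|}(2e\theta)^{|E\setminus E'|}\|A\|_2\le(7\theta)^{|E|}\|A\|_2 .\qquad∎$$

### 5.3 Proof of Proposition 3.1(b)

Suppose that $\Psi_{G,P}\ne0$ and $F=G\cup P$. Insert $\sum_S\mathsf P_S=1$ before and after each layer. This produces finite sets $S_0,\dots,S_{T+1}$ such that

$$\varnothing\ne S_0\subset X,\qquad\mathsf P_{S_{n+1}}\mathcal L_n\mathsf P_{S_n}\ne0\quad(0\le n\le T). \tag{5.4}$$

Call a vertex $v$ of layer $n$ *active* if $C_v$ meets $S_n\cup S_{n+1}$. Let $\Sigma$ be the union of $F$, $Z_0$, $Z_T$ and the set of active vertices. The terminal points are those of $F\cup Z_0\cup Z_T$. The classes are $Z_0$, $Z_T$, and one singleton for each remaining point of $F$. Thus $\mathsf r(\Sigma)\le2R$.

*Children.* Let $v=(z,n)\in\Sigma$ be non-terminal. It is active, and $\mathcal L_n$ contains $\mathcal G_v^0$ as a tensor factor. So $\mathcal G^0_v$ has a non-zero block from the support $S_n\cap C_v$ to the support $S_{n+1}\cap C_v$. Since $\mathcal G_v^0$ commutes with $\mathcal T_v$, both supports are non-empty. This excludes $n=0$, because $v\notin Z_0$. It also excludes $n=T$, because there $\mathcal G^0_v=\mathcal T_v$.

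For $0<n<T$ we have $\Pi\,\mathcal G_v^0\,\Pi=0$. Hence

$$C_v\subset S_n\qquad\text{or}\qquad C_v\subset S_{n+1}.$$

For each $\sigma\in\{\pm1\}^d$, the cubes of $(z+\sigma,n-1)$ and of $(z+\sigma,n+1)$ each share one site with $C_v$. In the first case all the vertices $(z+\sigma,n-1)$ are therefore active. In the second case all the vertices $(z+\sigma,n+1)$ are active. Choosing $\sigma=(1,\pm1,1,\dots,1)$ gives children $v^\pm$ as required in Lemma 4.1. This is the only place where $d\ge2$ is used.

*A chain from the origin to layer $T$.* Given $x_n\in S_n$, let $v$ be the vertex of layer $n$ whose cube contains $x_n$. Let $Y$ be the component of $v$ in $\{v\}\cup P_n$, for steps of size $2$. Then $Y\subset\Sigma$.

Every set $Y_i$ occurring in $\mathcal W_n^{P_n}$ is connected, so it is either contained in $Y$ or disjoint from it. In both cases $[\widetilde W_{Y_i},\cdot\,]$ commutes with $\mathcal T_Y:=\prod_{w\in Y}\mathcal T_w$. In the first case this holds because both products vanish. Hence $\mathcal L_n$ commutes with $\mathcal T_Y$.

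Since $\mathcal T_Y\mathsf P_{S_n}=0$, relation (5.4) forces $S_{n+1}$ to contain a site $x_{n+1}$ in some cube of $Y$. If $n<T$, the vertex of layer $n+1$ containing $x_{n+1}$ is active and lies at distance $1$ from $Y$.

Start from any $x_0\in S_0$. The set $Z_0$ contains the origin and is connected by steps of size $2$. We thus obtain a chain in $\Sigma$, with steps of size at most $2$, from the origin to a vertex of layer $T$.

*Conclusion.* Name the ends of this chain $a$ and $b$ in such a way that $y(a)\ge y(b)$, and apply Lemma 4.1. Write $n+2$ for the number of classes that it provides. The resulting walk, reversed if necessary, starts at the origin and visits at least $n$ distinct points of $F$. Its length $\ell$ satisfies

$$T\le\ell\le4(n+1)+4R\le4n+T/2 .$$

Therefore $n\ge T/8$ and $\ell\le8n$. ∎

## 6 Proof of Dynamical Consequences

### 6.1 Stability of Scrambling

*Proof of Theorem 2.1.* Set

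$$\theta=\frac1{28eC_1},\qquad\kappa_0=\log\frac1\theta,\qquad\delta_0=\min\{\theta,2^{-d-1}\},\qquad c=\frac1{32(1+\kappa_0)} .$$

Time reversal preserves the hypotheses up to a translation, because $\lambda(g^*)=\lambda(g)$. So we may assume $\Delta:=t-s>0$. By norm convergence of the truncated dynamics, we may also assume that $W$ has finitely many terms.

Let $X$ and $B$ have side at most $R$, with $1\le R\le c\Delta$. Then $\Delta\ge32$, and

$$T\ge\Delta-1\ge\Delta/2\ge8(R+1).$$

By Proposition 3.1 and Lemma 4.2(ii), the hypotheses of Lemma 4.3 hold for the vectors $\Psi_F/\|A\|_2$, with $\epsilon=7\theta$ and $n_0=T/16$. Hence

$$\|\mathcal D\,\mathcal U_{t,s}(A)\|_2\le e^{-\Delta/32}\|A\|_2 .$$

If $|S\setminus B|\le c\Delta$, then $\mathcal D$ is at least $e^{-c\kappa_0\Delta}$ on the range of $\mathsf P_S$. Since $c\kappa_0-1/32=-c$, this proves (2.2). ∎

*Proof of Theorem 2.2.* Group the sites into blocks of side $b$, and regard each block as one site of dimension $q^{b^d}$. By Proposition 2.4, for large $b$ there is a gate $g$ on a cube of blocks with $\lambda(g)<\delta_0$. Nearest-neighbour two-site unitaries generate a dense subgroup of the unitary group [6], so we may take $g$ to be a finite product of them.

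Using $g$ on every cube, we obtain a cube drive $H_0$ on the block lattice. On the original lattice it is a piecewise constant nearest-neighbour Hamiltonian, with period $2$ in time and period $2b$ in space.

A connected set $S$ is covered by a walk of length at most $2|S|$. Hence it meets at most $2^d(1+2|S|/b)$ blocks. If $b\ge2^{d+1}\kappa_0/\kappa$, it follows that every drive $W$ satisfies

$$\|W\|^{\rm av}_{\kappa_0,\ \rm blocks}\le b^de^{2^d\kappa_0}\,\|W\|^{\rm av}_\kappa .$$

The Fejér means of $H_0$ in time converge to it in $L^1$. So one of them, say $H_1$, satisfies $\|H_1-H_0\|^{\rm av}_{\kappa_0,\,\rm blocks}\le\delta_0/2$. By Theorem 2.1, $H_1+W$ is scrambling on the block lattice whenever $\sup_t\|W(t)\|_\kappa$ is small enough.

It is then scrambling on the original lattice with the same rate. Indeed, the blocks meeting a box $B$ of side $R$ form a box of blocks of side at most $R$. Moreover, a set $S$ meets at most $|S\setminus B|$ blocks outside that box.

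Put $H_*(\vartheta)=\pi^{-1}H_1(\vartheta/\pi)$. The statement for every $\gamma\ne0$ follows by rescaling time. For the last assertion, choose $l\in\mathbb Z^m$ with $\gamma:=\omega\cdot l\ne0$. Then the ball of radius $\varepsilon_*|\gamma|$ in $\mathcal O_{\kappa,\rho}$ centred at $\gamma H_*(l\cdot\varphi)$ has the required property. ∎

*Proof of Corollary 2.5.* Since $m\ge2$, the points

$$(J^0,\omega^0)=(j,w)/n,\qquad j\in\mathbb Z^r,\quad w\in\mathbb Z^m\text{ primitive},\quad n\ge1,$$

are dense in $\mathbb R^{r+m}$. At such a point there are $l_0\ne0$ and $l_1,\dots,l_r$ in $\mathbb Z^m$ with $\omega^0\cdot l_0=0$ and $\omega^0\cdot l_\alpha=J^0_\alpha$. For $(J,\omega)$ nearby, with $\gamma:=\omega\cdot l_0\ne0$, define

$$\mathsf R(\varphi)=e^{-\mathrm i\sum_\alpha(l_\alpha\cdot\varphi)N^{(\alpha)}},\qquad \varepsilon V(\varphi)=\gamma\,\mathsf R(\varphi)H_*(l_0\cdot\varphi)\mathsf R(\varphi)^*+\sum_\alpha(\omega\cdot l_\alpha-J_\alpha)N^{(\alpha)} .$$

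This $V$ is a nearest-neighbour trigonometric polynomial of fixed degree. Its norm $\|V\|_{\kappa,\rho}$ tends to $0$ as $(J,\omega)\to(J^0,\omega^0)$.

In the frame rotating with $\mathsf R(\omega t)$, the Hamiltonian $J\cdot N+\varepsilon V(\omega t)$ becomes $\gamma H_*(\gamma t)$. This change of frame is a product of one-site unitaries. It therefore preserves the norms $\|\cdot\|_\kappa$ and commutes with every $\mathsf P_S$. By Theorem 2.2, all drives near this one are scrambling.

The union of these neighbourhoods of the points $(J^0,\omega^0)$, each deprived of its hyperplane $\omega\cdot l_0=0$, is open and dense. ∎

### 6.2 Heating and Conservation Laws

*Proof of Theorem 2.3.* Write $\Delta=|t-s|$.

(i) Apply (2.2) with a box $B$ that supports $A'$, and use the Cauchy–Schwarz inequality.

(ii) Let $X$ be a box supporting $A$, and suppose first that $c\Delta$ exceeds its side. If $|S|\le c\Delta$, then $S$ lies in a box of side at most $c\Delta$, and item (i) applies. If $|S|>c\Delta$, we use $1\le e^{\kappa|S|-\kappa c\Delta}$. In both cases

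$$|\mathrm{tr}(Q_S\,\mathcal U_{t,s}(A))|\le\|A\|_2\,\|Q_S\|_{\rm op}\,e^{\kappa|S|}\,e^{-c\min\{1,\kappa\}\Delta}.$$

After enlarging the constant, this bound also holds for the remaining bounded range of $\Delta$. Summing it over the sets $S$ within distance $2v\Delta$ of $X$ costs a factor $C_A(1+\Delta)^d$.

For the other sets we use (2.1). Since $A$ is traceless, $\mathrm{tr}(Q_S\,\mathcal T_S\,\mathcal U_{t,s}(A))=0$. Also, $\mathcal T_S$ is an average of conjugations by unitaries supported in $S$. Therefore

$$|\mathrm{tr}(Q_S\,\mathcal U_{t,s}(A))|\le\|Q_S\|_{\rm op}\|(1-\mathcal T_S)\mathcal U_{t,s}(A)\|_{\rm op}\le C_A\|Q_S\|_{\rm op}\,e^{-\mu\,\mathrm{dist}(X,S)/2}.$$

The sum of these terms is exponentially small in $\Delta$, and (2.4) follows.

If $Q(t)$ is conserved, letting $t\to\infty$ gives $\sum_S\mathrm{tr}(Q_S(s)A)=0$ for every traceless local $A$. Taking $A=[O,O']$ with $O,O'$ local, we get $\mathrm{tr}([Q(s),O]\,O')=0$ for all $O'$. Hence $[Q(s),O]=0$.

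(iii) We use the standard relation between local randomization and operator size, see [26]. The ranges of the $\mathsf P_S$ are pairwise inequivalent irreducible representations of the group of one-site rotations, of dimension $(q^2-1)^{|S|}$. On the range of $\mathsf P_S$ we have $|\varrho(O)|\le\|O\|_{\rm op}\le q^{|S|/2}\|O\|_2$. Schur orthogonality then gives

$$\mathbb E|\varrho_u(O)|^2\le\sum_S\Big(\frac q{q^2-1}\Big)^{|S|}\|\mathsf P_SO\|_2^2\le\sum_S(2/3)^{|S|}\|\mathsf P_SO\|^2_2 .$$

This holds for local $O$, and extends to quasi-local $O$ by norm approximation. Take $O=A(t)$, and split the sum at $|S|=ct$. By (2.2), for large $t$,

$$\mathbb E|\varrho_u(A(t))|^2\le2e^{-ct/3}\|A\|_2^2 .$$

The function $t\mapsto\varrho_u(A(t))$ is Lipschitz, uniformly in $u$, because $\sup_t\|[H(t),A]\|_{\rm op}<\infty$. Take $\lceil e^{cn/10}\rceil$ equally spaced times in $[n,n+1]$. By Chebyshev's inequality, the probability that $|\varrho_u(A(t))|>e^{-cn/10}$ at one of them is $O(e^{3cn/10-cn/3})$. This is summable in $n$. The Borel–Cantelli lemma, applied to a countable basis of the traceless local operators, completes the proof. ∎

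## Appendix A. Proof of Proposition 2.4

We adapt the comparison with Gaussian matrices used by Pisier [24]. Let $N=q^{2^d}$, and write $\mathcal T=\mathcal T_C$.

Order the sites of $C$, and split $\Pi=\sum_{x\in C}\Pi_x$ according to the first site missing from the support. Then $\Pi_x\le\mathcal T_x-\mathcal T$, and $\mathrm{Ad}_g\mathcal T=\mathcal T\mathrm{Ad}_g=\mathcal T$. Therefore

$$\lambda(g)\le\sum_{x,x'\in C}\|\mathcal T_{x'}(\mathrm{Ad}_g-\mathcal T)\mathcal T_x\|. \tag{A.1}$$

*Comparison with a Gaussian matrix.* Let $\Gamma$ be an $N\times N$ matrix with independent complex Gaussian entries of variance $1/N$. In the polar decomposition $\Gamma=g|\Gamma|$, the unitary $g$ is Haar distributed and independent of $|\Gamma|$. By unitary invariance,

$$\mathbb E\,\mathrm{Ad}_\Gamma=\mathcal T,\qquad\mathbb E\,\mathrm{Ad}_{|\Gamma|}=\mathcal T+\xi(1-\mathcal T)$$

for some real $\xi$. Taking the trace of the second map gives $1+\xi(N^2-1)=N^2\,\mathbb E(\mathrm{tr}|\Gamma|)^2$.

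Since $\mathbb E\,\mathrm{tr}|\Gamma|^2=1$ and $\mathbb E\,\mathrm{tr}|\Gamma|^4=2$, Hölder's inequality gives $\mathbb E\,\mathrm{tr}|\Gamma|\ge2^{-1/2}$. Hence $\xi\ge1/3$. Moreover,

$$\mathbb E[\mathrm{Ad}_\Gamma-\mathcal T\mid g]=\xi\,(\mathrm{Ad}_g-\mathcal T).$$

By Jensen's inequality, each term of (A.1) has expectation at most $3\,\mathbb E\|\mathcal T_{x'}(\mathrm{Ad}_\Gamma-\mathbb E\,\mathrm{Ad}_\Gamma)\mathcal T_x\|$.

*Reduction to independent blocks.* Cut $\Gamma$ into $q^2$ blocks, according to a basis of the site $x$ in the domain and a basis of the site $x'$ in the range. The blocks are $q^{-1/2}Y_a$, where the $Y_a$ are independent Gaussian matrices of size $M=N/q$ with entries of variance $1/M$. As a map between the ranges of $\mathcal T_x$ and $\mathcal T_{x'}$,

$$\mathcal T_{x'}\mathrm{Ad}_\Gamma\mathcal T_x\;\simeq\;q^{-2}\sum_{a=1}^{q^2}Y_a\otimes\overline{Y_a}.$$

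Let $Y_a'$ be independent copies. Put $Z_a=(Y_a+Y'_a)/\sqrt2$ and $Z'_a=(Y_a-Y_a')/\sqrt2$. These matrices are again independent and have the same law, and

$$Y_a\otimes\overline{Y_a}-Y'_a\otimes\overline{Y'_a}=Z_a\otimes\overline{Z'_a}+Z'_a\otimes\overline{Z_a}.$$

By symmetrization, each term of (A.1) thus has expectation at most $6q^{-2}\,\mathbb E\|\Xi\|$, where $\Xi=\sum_aZ_a\otimes\overline{Z'_a}$.

*Moment estimate.* Let $\mathrm{Tr}$ be the unnormalized trace, and for $\mathbf a=(a_1,\dots,a_{2p})$ put

$$\mu(\mathbf a)=\mathbb E\,\mathrm{Tr}\big(Z^*_{a_1}Z_{a_2}\cdots Z^*_{a_{2p-1}}Z_{a_{2p}}\big).$$

By Wick's theorem, $0\le\mu(\mathbf a)\le\mathbb E\,\mathrm{Tr}|Z_1|^{2p}$. Since $\sum_aZ_a$ has the law of $qZ_1$, we also have $\sum_{\mathbf a}\mu(\mathbf a)=q^{2p}\,\mathbb E\,\mathrm{Tr}|Z_1|^{2p}$. Hence

$$\mathbb E\|\Xi\|^{2p}\le\mathbb E\,\mathrm{Tr}|\Xi|^{2p}=\sum_{\mathbf a}\mu(\mathbf a)^2\le q^{2p}\big(M\,\mathbb E\|Z_1\|^{2p}\big)^2 .$$

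Take $p=M$. The standard Gaussian bound $\mathbb P(\|Z_1\|>C+s)\le e^{-Ms^2}$ shows that $(M\,\mathbb E\|Z_1\|^{2M})^{1/M}$ is bounded by an absolute constant. Thus $\mathbb E\|\Xi\|\le C'q$, and (A.1) gives $\mathbb E\lambda(g)\le6C'4^d/q$. ∎
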